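\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Lap}{\Delta}
\newcommand{\abs}[1]{{\left\lvert{#1}\right\rvert}}
\newcommand{\norm}[1]{{\left\lVert{#1}\right\rVert}}
\newcommand{\ang}[1]{{\left\langle{#1}\right\rangle}}
\newcommand{\pa}{{\partial}}
\newcommand{\nd}{{\partial_N}}
\newcommand{\ep}{{\epsilon}}
\newcommand{\TT}{\mathbb T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand\div{\operatorname{div}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title[Sharp spreading of quasimodes]{Sharp bounds on the spreading of quasimodes in the Bunimovich stadium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

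\begin{abstract}
Let $S=R\cup W$ be a Bunimovich stadium, with central rectangle $R$ and
semicircular wings $W$. Burq, Hassell and Wunsch showed that the $L^2(W)$ norm
of a normalized Dirichlet eigenfunction with eigenvalue $\lambda^2$ is at least
$c\lambda^{-2}$, and that of an $o(1)$ quasimode at least $c\lambda^{-4}$. We
prove the lower bound $c\lambda^{-3/4}$ in both cases, and show that for $o(1)$
quasimodes this power is optimal in every stadium. The quasimodes which show
this vanish outside a $\lambda^{-1/4}$ neighbourhood of $R$. We also prove that
almost every stadium has a sequence of exact eigenfunctions concentrating on
$R$, whose norm at any positive distance from $R$ is $O(\lambda^{-1/4})$.
\end{abstract}

\maketitle

\section{Introduction}

Up to a dilation, a Bunimovich stadium $S$ consists of a rectangle
$R=[-\alpha,\alpha]\times[-1,1]$ and the wings $W=W_+\cup W_-$, two half-discs of
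radius one attached to its vertical sides. The billiard flow in $S$ is ergodic
\cite{Bun}, so a density one sequence of Dirichlet eigenfunctions
equidistributes \cite{GL}. Hassell \cite{Ha} proved that for almost every
$\alpha$ there are exceptions. These are expected to include ``bouncing ball
modes'' \cite{OH,BSS}, which live on the vertical orbits in $R$. The subject of
this paper is how little such a mode can leak into the wings.

We write $\Lap=-\pa_x^2-\pa_y^2$, $\norm{\cdot}$ for the norm of $L^2(S)$, and
$w=\abs{x}-\alpha$, which in the wings is the distance to $R$. Consider
$u_\lambda\in H^2(S)$ with
\begin{equation}\label{quasimode}
(\Lap-\lambda^2)u_\lambda=f_\lambda,\qquad u_\lambda|_{\pa S}=0,\qquad
\norm{u_\lambda}=1 .
\end{equation}
A sequence of such functions with $\lambda\to\infty$ is an $o(1)$ quasimode if
$\norm{f_\lambda}\to0$, and quasimodes of other orders are defined in the same
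way. There are $O(1)$ quasimodes supported in $R$, so no lower bound in $W$ holds
for that class.

Burq and Zworski \cite{BZ} showed that an $o(1)$ quasimode keeps a fixed
proportion of its mass in any neighbourhood of the wings. For the wings
themselves, Burq, Hassell and Wunsch \cite{BHW} proved that
$\norm{u_\lambda}_{L^2(W)}\ge c\lambda^{-4}$ for $o(1)$ quasimodes, and
$\norm{u_\lambda}_{L^2(W)}\ge c\lambda^{-2}$ for $o(\lambda^{-2})$ quasimodes.
They asked whether there is also a polynomial lower bound at a positive distance
from $R$. Hillairet and Marzuola \cite{HM} obtained the bound
$c\lambda^{-(5+8\ep)/3}$ for eigenfunctions whose eigenvalue is at distance more
than $\lambda^{-2\ep}$ from the Dirichlet spectrum of $R$. For
$O(\lambda^{-\ep})$ quasimodes, Christianson \cite{Ch} obtained the bound
$c\lambda^{-2-\delta}$, $\delta>0$, for the $L^2(W)$ norm of at least one of
$u_\lambda$, $\lambda^{-1}\pa_xu_\lambda$, $\lambda^{-2}\pa_x^2u_\lambda$.

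In the opposite direction, Li and Zworski \cite{LZ} recently constructed $o(1)$
quasimodes, and then eigenfunctions, concentrating on the rectangle in stadia
with elliptical wings. Their results hold for almost every value of a parameter
which stretches the wings. They therefore do not cover semicircular wings, and
they give no rate.

Our main result determines the optimal power of $\lambda$ for $o(1)$ quasimodes.
For $\lambda\ge2$ let $k(\lambda)=(\lambda^2-(m\pi/2)^2)^{1/2}$, where $m$ is the
largest integer with $m\pi/2\le\lambda$. Thus
$0\le k(\lambda)\le(\pi\lambda)^{1/2}$.

\begin{theorem}\label{main}
Let $\alpha>0$. There is a constant $C$, depending only on $\alpha$, such that
every solution of \eqref{quasimode} with $\lambda\ge2$ satisfies
\begin{equation}\label{lower}
1\le C\norm{f_\lambda}+C\,\frac{\lambda^{3/4}}{1+k(\lambda)}\,
\norm{u_\lambda}_{L^2(W)} .
\end{equation}
In particular, for eigenfunctions and $o(1)$ quasimodes, and large $\lambda$,
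\begin{equation}\label{threequarters}
\norm{u_\lambda}_{L^2(W)}\ge c\lambda^{-3/4}.
\end{equation}
Conversely, for any function $\omega(\lambda)\to\infty$ there is an $o(1)$
quasimode with
\begin{equation}\label{sharp}
\norm{u_\lambda}_{L^2(W)}\le\omega(\lambda)\lambda^{-3/4},\qquad
u_\lambda=0\ \text{ where } w\ge\lambda^{-1/4}.
\end{equation}
\end{theorem}

So the factor $\lambda^{3/4}$ in \eqref{lower} cannot be replaced by any
$o(\lambda^{3/4})$, however large $C$ is taken. The second part of \eqref{sharp}
answers the question of \cite{BHW} in the negative for $o(1)$ quasimodes. When
$\lambda$ stays a fixed distance away from $\frac\pi2\mathbb Z$, \eqref{lower}
improves \eqref{threequarters} to $c\lambda^{-1/4}$.

The proof of \eqref{sharp} also leads to exact bouncing ball modes. To our
knowledge their existence was not known for any stadium with semicircular wings.

\begin{theorem}\label{eigen}
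For almost every $\alpha>0$ there are a constant $C$ and a sequence of normalized
Dirichlet eigenfunctions $u_\lambda$ of $S$, $\lambda\to\infty$, with
\begin{equation}\label{bb}
\norm{\pa_xu_\lambda}\le C\lambda^{3/4},\qquad
\norm{w\,u_\lambda}_{L^2(W)}\le C\lambda^{-1/4}.
\end{equation}
\end{theorem}

The exponent $3/4$ can be guessed as follows. A vertical wave of frequency
$\lambda$ meets in the wing an effective potential $\lambda^2w^2$, and so
penetrates to a depth $\lambda^{-1/2}$. If its horizontal derivative is of size
one, its amplitude in this layer is $\lambda^{-1/2}$ and its norm there is
$\lambda^{-3/4}$. The difficulty in \eqref{sharp} is that the layer also radiates
oblique waves back into $R$, and cutting these off costs an error of size one. We
choose $\lambda$ so that the slowest oblique waves cross $R$ with almost no change
of phase. They then behave as if the two wings formed a disc, and in the disc they
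can be cut off at small cost.

\section{Preliminaries to the estimates in the wings}

Put $P=\Lap-\lambda^2$. Constants may depend on $\alpha$. We fix
$\chi\in C_c^\infty((-\frac12,\frac12))$ equal to $1$ near $0$. In the coordinates
$(w,y)$ the wing $W_+$ is the half-disc $w\ge0$, $w^2+y^2\le1$, and we call the
curved part of its boundary the arc. If $u,v\in H^2(W_+)$ vanish on the arc, then
\begin{equation}\label{green}
\int_{W_+}\big(Pu\,\bar v-u\,\overline{Pv}\big)\,dw\,dy
=\int_{w=0}(u_w\bar v-u\bar v_w)\,dy .
\end{equation}
As in \cite{BSS,HM,Ch}, we straighten the wing by setting $t=y(1-w^2)^{-1/2}$. If
$v(w,y)=V(w,t)$, then
\begin{equation}\label{straight}
-\Lap v=\Big(\pa_w+\frac{wt}{1-w^2}\,\pa_t\Big)^2V+\frac1{1-w^2}\,\pa_t^2V .
\end{equation}
The functions $v$ and $V$ have the same Cauchy data at $w=0$, and for
$w\le\frac12$ the area element is comparable to $dw\,dt$.

In Section \ref{sec:bb} we shall need some Rellich identities of the kind used in
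\cite{BHW}.

\begin{lemma}\label{rellich}
Let $u\in H^2(W_+)$ vanish on the arc and satisfy $Pu=0$. Put
$\cE=\int_{\mathrm{arc}}w\abs{\nd u}^2\,dl$, where $\nd$ is the outward normal
derivative. Then, with norms in $L^2(W_+)$,
\begin{gather}
\cE=\int_{w=0}\big(\abs{u_w}^2-\abs{u_y}^2+\lambda^2\abs u^2\big)\,dy,\label{R1}\\
2\norm{u_w}^2+\Re\int_{w=0}u_w\bar u\,dy\le\cE,\label{R2}\\
\lambda^2\norm{wu}^2\le\cE+5\norm{u_w}^2,\qquad
\norm u^2\le2\norm{wu}\norm{u_w}.\label{R3}
\end{gather}
\end{lemma}

\begin{proof}
Let $A$ be a real vector field and $\ell=\abs{\nabla u}^2-\lambda^2\abs u^2$. Then
\begin{equation}\label{divid}
\div\big(2\Re(Au\,\nabla\bar u)-\ell A\big)
=2\Re\sum_{i,k}(\pa_iA_k)\,\pa_ku\,\pa_i\bar u-\ell\div A .
\end{equation}
The flux through the arc is $\int(A\cdot N)\abs{\nd u}^2dl$, where $N=(w,y)$. Taking
$A=\pa_w$ gives \eqref{R1}. Taking $A=w\pa_w$ gives \eqref{R2}, because
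$\int_{W_+}\ell=-\Re\int_{w=0}u_w\bar u$. Taking $A=w^2y\pa_y$ gives
$$
\lambda^2\norm{wu}^2+\norm{wu_y}^2\le\cE+\norm{u_w}^2+4\norm{wu_y}\norm{u_w},
$$
and hence the first part of \eqref{R3}. The second follows by integrating
$\pa_w(w\abs u^2)$.
\end{proof}

\section{Proof of \eqref{lower}}

We drop the subscript $\lambda$. In $R$ we expand $u$ and $f$ in the orthonormal
basis $e_m(y)=\sin(\frac{m\pi}2(y+1))$, $m\ge1$. The coefficients satisfy
$$
-u_m''-z_mu_m=f_m,\qquad z_m=\lambda^2-(m\pi/2)^2 .
$$
Put $a_m=u_m(\alpha)$, $b_m=u_m'(\alpha)$, $\kappa_m=(\lambda+\abs{z_m})^{1/2}$ and
$M=\norm u_{L^2(W)}+\lambda^{-1}\norm f$.

\begin{lemma}\label{cauchy}
We have
$$
\sum_{z_m\ge-\lambda}\big(\abs{a_m}^2+\kappa_m^{-2}\abs{b_m}^2\big)\le
C\lambda^{1/2}M^2,\qquad
\sum_{z_m<-\lambda}\kappa_m^{-1}\abs{a_m}^2\le CM^2,
$$
and the same bounds hold for the Cauchy data at $x=-\alpha$.
\end{lemma}

\begin{proof}
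We apply \eqref{green} to $u$ and a finite sum $v=\sum V_m(w)e_m(t)$, with $V_m$
vanishing for $w\ge\frac12$. This gives
\begin{equation}\label{test}
\Big|\sum b_m\overline{V_m(0)}-a_m\overline{V_m'(0)}\Big|
\le M\big(\norm{Pv}_{L^2(W_+)}+\lambda\norm v_{L^2(W_+)}\big).
\end{equation}
By \eqref{straight}, $-\Lap v$ differs from $V_{ww}+V_{tt}$ by
$O(w\abs{V_{wt}}+\abs{V_t}+w^2\abs{V_{tt}})$. Since both the $e_m$ and the $e_m'$
are orthogonal systems,
\begin{equation}\label{residual}
\norm{Pv}^2_{L^2(W_+)}\le C\sum_m\int_0^{1/2}\!\!
\big(\abs{V_m''+z_mV_m}+mw\abs{V_m'}+(m+m^2w^2)\abs{V_m}\big)^2dw .
\end{equation}

First let $m$ range over the indices with $z_m\ge-\lambda$, so that
$m\le C\lambda$. Put $\rho_m^2=\abs{a_m}^2+\kappa_m^{-2}\abs{b_m}^2$ and
$V_m=\chi(\lambda^{1/2}w)Y_m(w)$, where
$$
Y_m''+z_mY_m=0,\qquad Y_m(0)=\kappa_m^{-2}b_m,\qquad Y_m'(0)=-a_m .
$$
On $[0,\lambda^{-1/2}]$ we have $\kappa_m\abs{Y_m}+\abs{Y_m'}\le C\rho_m$. This
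follows by rescaling if $\abs{z_m}\le\lambda$, and from the constancy of
$z_m\abs{Y_m}^2+\abs{Y_m'}^2$ if $z_m>\lambda$. As $\kappa_m\ge\lambda^{1/2}$, each
term in the bracket in \eqref{residual} is $O(\lambda^{1/2}\rho_m)$, and so is
$\lambda\abs{V_m}$. The support has length at most $\lambda^{-1/2}$, so \eqref{test}
becomes $\sum\rho_m^2\le CM(\lambda^{1/2}\sum\rho_m^2)^{1/2}$. This is the first
bound.

Now let $m$ range over finitely many indices with $z_m<-\lambda$, and put
$V_m=-\kappa_m^{-1}a_m\,w\chi(\kappa_mw)$. Since $m\le C\kappa_m^2$, each term in the
bracket, and also $\lambda\abs{V_m}$, is $O(\abs{a_m})$ on an interval of length
$\kappa_m^{-1}$. Thus \eqref{test} becomes
$\sum\kappa_m^{-1}\abs{a_m}^2\le CM(\sum\kappa_m^{-1}\abs{a_m}^2)^{1/2}$, which gives
the second bound. The left wing is treated in the same way.
\end{proof}

We now solve for $u_m$ on $[-\alpha,\alpha]$. If $z_m\ge0$, then
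$z_m^{1/2}\ge k(\lambda)$, and Duhamel's formula from $x=\alpha$ gives
$$
\norm{u_m}_{L^2}\le C\abs{a_m}+C\,\frac{\abs{b_m}+\norm{f_m}_{L^2}}{1+z_m^{1/2}}
\le\frac{C\lambda^{1/2}}{1+k(\lambda)}\,\rho_m+C\norm{f_m}_{L^2}.
$$
If $z_m<0$, we solve the Dirichlet problem instead and obtain
$$
\norm{u_m}_{L^2}\le C(1+\abs{z_m})^{-1/4}\big(\abs{u_m(\alpha)}+\abs{u_m(-\alpha)}\big)
+C\norm{f_m}_{L^2}.
$$
Squaring, summing, and using Lemma \ref{cauchy} together with
$1+k(\lambda)\le C\lambda^{1/2}$, we find
$\norm u_{L^2(R)}\le C\norm f+C\lambda^{3/4}(1+k(\lambda))^{-1}M$. This proves
\eqref{lower}, and \eqref{threequarters} follows.

\section{Preliminaries to the constructions}\label{sec:model}

From now on $n$ is a large integer, $\mu=\pi n$, and $\lambda^2=\mu^2+O(1)$. We work
with functions odd in $y$, and relabel the transverse modes by their distance from
the threshold $\mu$. For $w\le0$ we write
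$$
v=\sum_{j<n}v_j\sin(\pi(n-j)y),\qquad z_j=\lambda^2-\pi^2(n-j)^2,
$$
and we let $a_j$, $b_j$ be the values of $v_j$, $\pa_wv_j$ at the entrance $w=0$ of
$W_+$. For $j\ne0$, $z_j$ has the sign of $j$, and $\abs{z_j}$ is comparable to
$\abs j(n+\abs j)$. The aim of this section is Proposition \ref{key}, on which both
\eqref{sharp} and \eqref{bb} rest.

We describe the layer $w\sim\mu^{-1/2}$ by the classical parabolic approximation
(see \cite{BB}), in the variable $X=\mu^{1/2}w$. A \emph{model solution} is a smooth
function $\psi$ on $[0,\infty)\times[-1,1]$, rapidly decreasing in $X$ with all its
derivatives, such that
\begin{equation}\label{model}
2i\psi_t+\psi_{XX}=0,\qquad\psi(X,1)=e^{iX^2}\psi(X,-1).
\end{equation}
We put $\norm\psi_{(s)}=\sum_{p+q\le s}\norm{X^p\pa_X^q\psi}_{L^2}$. The traces
$\psi(0,\cdot)$ and $\psi_X(0,\cdot)$ are continuous and piecewise smooth on
$\TT=\mathbb R/2\mathbb Z$, so they lie in $H^s(\TT)$ for all $s<3/2$.

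\begin{lemma}\label{transplant}
For each model solution $\psi$ there is a smooth function $\Psi$ on $W_+$, vanishing
on the arc and for $w\ge\frac12\mu^{-1/4}$, such that
$$
\norm\Psi_{L^2(W_+)}\le C\mu^{-1/4}\norm\psi_{(0)},\qquad
\norm{P\Psi}_{L^2(W_+)}\le C\mu^{-1/4}\norm\psi_{(4)},
$$
and such that $\Psi(0,y)$ and $\Psi_w(0,y)$ are twice the odd parts of
$e^{i\mu y}\psi(0,y)$ and $\mu^{1/2}e^{i\mu y}\psi_X(0,y)$.
\end{lemma}

\begin{proof}
Put $\tilde\psi=e^{-iX^2t/2}\psi$ and
$V=\chi(\mu^{1/4}w)e^{i\mu t}\tilde\psi(\mu^{1/2}w,t)$. By \eqref{model},
$V(w,1)=V(w,-1)$. Hence $\Psi=V(w,t)-V(w,-t)$ vanishes on the arc, and only the
bound on $P\Psi$ needs proof. Let $L=\pa_X+iXt$, $Z=\pa_t+iX^2$ and
$\tau=(1-w^2)^{-1}$. Then
\begin{align*}
e^{-i\mu t}(\pa_w+\tau wt\pa_t)e^{i\mu t}&=\mu^{1/2}L+\mu^{-1/2}\tau XtZ,\\
e^{-i\mu t}(\tau\pa_t^2+\mu^2)e^{i\mu t}&=\mu(2i\pa_t-X^2)+\tau Z^2 .
\end{align*}
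By \eqref{straight}, the operator $-e^{-i\mu t}Pe^{i\mu t}$ therefore equals
$$
\mu(L^2+2i\pa_t-X^2)
+\big(L\tau XtZ+\tau XtZL+\tau^2w^2(tZ)^2+\tau Z^2+\lambda^2-\mu^2\big).
$$
The first term annihilates $\tilde\psi$. Give $X$ and $\pa_X$ weight one, and $\pa_t$
weight two. For $w\le\frac12$ the second term has weight at most four and bounded
coefficients. The same holds for the commutator with $\chi(\mu^{1/4}w)$, since
$\mu^{1/4}\le CX$ on its support. Using \eqref{model} to replace $\pa_t$ by
$\frac i2\pa_X^2$, and $dw=\mu^{-1/2}dX$, we obtain the bound.
\end{proof}

Model solutions can be written down explicitly. Let $U(t)=e^{it\pa_X^2/2}$ be the
free propagator on the line, with kernel $K_t(X)=(2\pi it)^{-1/2}e^{iX^2/2t}$.
Composing the kernels shows that $T=U(1)e^{-iX^2}U(1)$ is given by
\begin{equation}\label{T}
Tg(Y)=-ie^{iY^2}g(-Y),\qquad\text{so that}\qquad T^2=-e^{2iY^2}.
\end{equation}
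This is the step where we use that the wings are semicircles. If $g_+$ and $g_-$ are
Schwartz functions which agree on $[0,\infty)$, then
\begin{equation}\label{recipe}
r(\cdot,t)=U(t)g_\pm\quad\text{for }\pm t\ge0
\end{equation}
is a smooth, rapidly decreasing solution of $2ir_t+r_{XX}=0$ on $X\ge0$, and
\begin{equation}\label{defect}
r(\cdot,1)-e^{iX^2}r(\cdot,-1)=e^{iX^2}U(-1)(Tg_+-g_-).
\end{equation}

\begin{lemma}\label{evanescent}
Let $j\le-1$ and $\kappa=(2\pi\abs j)^{1/2}$. There is a model solution
$\psi=e^{-\kappa X-i\pi jt}+r$ with $\norm\psi_{(0)}\le C\kappa^{-1/2}$,
$\norm\psi_{(4)}\le C\kappa^{7/2}$ and
$$
\norm{r(0,\cdot)}_{H^{5/4}(\TT)}+\norm{r_X(0,\cdot)}_{H^{3/4}(\TT)}\le C\kappa^{-1/2}.
$$
\end{lemma}

\begin{proof}
The exponential solves the differential equation in \eqref{model}. Fix a Schwartz
function $\varphi$ equal to $e^{-X}$ for $X\ge0$. It suffices to make \eqref{defect}
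equal to $h=(-1)^j(e^{iX^2}-1)\varphi(\kappa X)$, that is, to solve
$$
Tg_+-g_-=G,\qquad G=U(1)e^{-iX^2}h .
$$
Write $G=\chi G+G_++G_-$, where $G_\pm$ is the part of $(1-\chi)G$ supported in
$\pm Y>0$. Since $1+e^{2iY^2}\ne0$ on the support of $\chi$, \eqref{T} shows that
$g_0=-(T+1)(1+e^{2iY^2})^{-1}\chi G$ solves $(T-1)g_0=\chi G$. We take
$$
g_+=g_0+T^{-1}G_+,\qquad g_-=g_0-G_- .
$$
These agree on $[0,\infty)$ and solve the equation.

Let $\Sigma^s$ be the space with norm
$\sum_{p+q\le s}\norm{X^p\pa_X^qg}_{L^2(\mathbb R)}$. All the operators just used are
bounded on $\Sigma^s$, as is $U(t)$, uniformly for $\abs t\le1$. Since
$e^{iX^2}-1$ vanishes to second order at $0$, we get
$\norm{g_\pm}_{\Sigma^s}\le C\norm h_{\Sigma^s}\le C\kappa^{s-5/2}$ for $s=0,2,4$. The
bounds on $\psi$ follow. For the traces we use the local smoothing estimate
(cf.\ \cite{KPV})
$$
\norm{(U(t)g)(0)}_{H^{5/4}(-1,1)}+\norm{(U(t)g')(0)}_{H^{3/4}(-1,1)}\le C\norm g_{H^2}.
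$$
It follows from Plancherel's theorem in the variable $\xi^2/2$ for the frequencies
$\abs\xi\ge1$, and is trivial for the others. The traces of $r$ are continuous on
$\TT$, because $h(0)=h'(0)=0$. Finally, for $1/2<s<3/2$, the $H^s(\TT)$ norm of a
continuous function is controlled by its $H^s$ norms on $(-1,0)$ and $(0,1)$.
\end{proof}

The next lemma is a uniqueness theorem. Its proof plays off periodicity in $t$
against periodicity in $-1/t$, an idea familiar from the work of Hedenmalm and
Montes-Rodr\'\i guez \cite{HMR} and of Radchenko and Viazovska \cite{RV}.

\begin{lemma}\label{rigid}
Let $A=\sum_{j\le0}A_je^{-i\pi jt}\in L^2(\TT)$ and $B\in H^{-1/2}(\TT)$. If
\begin{equation}\label{orth}
\ang{A,\psi_X(0,\cdot)}=\ang{B,\psi(0,\cdot)}
\end{equation}
for every model solution $\psi$, then $A=0$.
\end{lemma}

\begin{proof}
For $g\in C_c^\infty((0,\infty))$, the choice $g_\pm=g+T^{\mp1}g$ in \eqref{recipe}
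gives a model solution. Put $m_\pm(Y)=1\pm ie^{\mp iY^2}$. For $\pm t>0$ the traces
of this solution are
$$
\psi(0,t)=\int_0^\infty K_t\,m_\pm\,g\,dY,\qquad
\psi_X(0,t)=\int_0^\infty K_t'\,(m_\pm-2)\,g\,dY .
$$
Both $m_+$ and $m_-$ vanish when $\sigma=Y^2/2$ equals $\sigma_q=\pi(q-\frac14)$,
$q=1,2,\dots$. Fix $q$ and an even $\rho\in C_c^\infty((-1,1))$ of integral one. For
$0<\delta<1$ we choose $g$ so that
$g\,dY=\rho_\delta\,d\sigma$, where
$\rho_\delta(\sigma)=\delta^{-1}\rho((\sigma-\sigma_q)/\delta)$.

We first show that the terms containing $m_\pm$ drop out of \eqref{orth} as
$\delta\to0$. With $F(s)=\int e^{is\tau}\rho(\tau)\,d\tau$,
$$
\psi(0,t)=(2\pi it)^{-1/2}e^{i\sigma_q/t}\big(F(\delta/t)-F(\delta/t\mp2\delta)\big).
$$
Since $F$ is Schwartz and $F'(0)=0$, for every $N$ we have
$$
\abs{\psi(0,t)}\le C\delta^2\abs t^{-3/2}\ang{\delta/t}^{-N},\qquad
\abs{\psi_t(0,t)}\le C\delta\abs t^{-5/2}\ang{\delta/t}^{-N}.
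$$
Thus $\psi(0,\cdot)$ is $O(\delta)$ in $L^2$ and $O(\delta^{-1})$ in $H^1(\TT)$. It is
therefore bounded in $H^{1/2}(\TT)$ and tends weakly to zero there, so
$\ang{B,\psi(0,\cdot)}\to0$. Similarly,
$\int K_t'm_\pm g\,dY=O(\delta\abs t^{-3/2}\ang{\delta/t}^{-N})$ is bounded in $L^2$
and tends weakly to zero. What remains of \eqref{orth} is
\begin{equation}\label{remains}
\int_{-1}^1A(t)\Phi_\delta(t)\,dt\to0,\qquad
\Phi_\delta(t)=(-it)^{-3/2}\int\sigma^{1/2}e^{-i\sigma/t}\rho_\delta(\sigma)\,d\sigma,
\end{equation}
where powers are given their principal values.

The function $A$ extends holomorphically to $\Im t>0$. It has boundary values in
$L^2$, and $\abs{A(t)}\le C(1+(\Im t)^{-1/2})$. The function $\Phi_\delta$ is also
holomorphic there. It is continuous up to the real axis, including at $t=0$, as one
sees by integrating by parts in $\sigma$. So we may move the contour in
\eqref{remains} to the upper unit semicircle $\Gamma$, and then let $\delta\to0$.
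Substituting $t=-1/s$ gives
$$
\int_\Gamma\tilde A(s)e^{i\sigma_qs}\,ds=0,\qquad\tilde A(s)=(-is)^{-1/2}A(-1/s).
$$
In the part of the strip $\abs{\Re s}\le1$ above $\Gamma$ we have
$\abs{\tilde A(s)}\le C(1+(\Im s)^{-1/2})$, so $\Gamma$ may be pushed up onto the two
vertical sides. Since $e^{2i\sigma_q}=-i$, we obtain
$$
\int_0^\infty\big(\tilde A(1+iy)-i\tilde A(-1+iy)\big)e^{\pi y/4}e^{-\pi qy}\,dy=0,
\qquad q=1,2,\dots
$$
By the Weierstrass theorem in the variable $e^{-\pi y}$, the bracket vanishes. Hence
$\tilde A(s+2)=i\tilde A(s)$ throughout the half-plane, and the nontangential
boundary values of $\abs{\tilde A}$ are $2$-periodic. But
$$
\int_{\abs s>1}\abs{\tilde A(s)}^2\,\frac{ds}{\abs s}=\int_{-1}^1\abs{A(t)}^2\,dt<\infty,
$$
which for a periodic function is possible only if it vanishes.
\end{proof}

\begin{proposition}\label{key}
Let $n\to\infty$ along a sequence, and put $W'=W_+\cap\{w\le\frac12\mu^{-1/4}\}$. For
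each $n$ let $v\in H^2(W')$ be odd in $y$ and vanish on the arc. Suppose that
\begin{enumerate}
\item[(i)] $\norm v_{L^2(W')}=O(\mu^{1/4})$ and $\norm{Pv}_{L^2(W')}=o(\mu^{3/4})$;
\item[(ii)] $\sum_{0\le j<n}\big(\abs{a_j}^2+\mu^{-1}(1+j)^{-1}\abs{b_j}^2\big)=O(1)$,
and $a_j\to0$ for each fixed $j\ge1$;
\item[(iii)] $b_j=\gamma_ja_j$ for $j<0$, where $0\le\gamma_j\le C\abs{z_j}^{1/2}$;
\item[(iv)] $\sum_{j<-\sqrt n}\abs j^{-3/2}(1+\abs j/n)\abs{a_j}^2=O(1)$.
\end{enumerate}
Then $a_0\to0$.
\end{proposition}

\begin{proof}
Suppose that $\abs{a_0}\ge c>0$ along a subsequence. Define functions on $\TT$ by
$$
A(t)=e^{-i\mu t}v(0,t),\qquad B(t)=\mu^{-1/2}e^{-i\mu t}v_w(0,t).
$$
For $j<n$ the coefficient of $e^{-i\pi jt}$ is $a_j/2i$ in $A$, and
$\mu^{-1/2}b_j/2i$ in $B$. The coefficients of index $2n-j$ are the negatives of
these, and those of index $n$ vanish. Since $\abs{2n-j}\ge\abs j$ for $j<n$, we have
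$\norm A_{H^{-3/4}}+\norm B_{H^{-5/4}}\le C\cN$, where
$$
\cN^2=\sum_{j<n}\big(\ang j^{-3/2}\abs{a_j}^2+\mu^{-1}\ang j^{-5/2}\abs{b_j}^2\big)<\infty .
$$
Apply \eqref{green} to $v$ and the function $\Psi$ of Lemma \ref{transplant}. By (i),
\begin{equation}\label{almostorth}
\abs{\ang{B,\psi(0,\cdot)}-\ang{A,\psi_X(0,\cdot)}}
\le o(1)\norm\psi_{(0)}+C\mu^{-1/2}\norm\psi_{(4)},
\end{equation}
uniformly over model solutions $\psi$.

Take for $\psi$ the solution of Lemma \ref{evanescent}. Inside the absolute value in
\eqref{almostorth}, the exponential contributes $-i(\mu^{-1/2}\gamma_j+\kappa)a_j$,
and $r$ contributes $O(\kappa^{-1/2}\cN)$. Since $\gamma_j\ge0$,
\begin{equation}\label{pointwise}
\abs{a_j}\le C\abs j^{-3/4}(\cN+1)+C\mu^{-1/2}\abs j^{5/4},\qquad j<0 .
\end{equation}
By (iii), the term of $\cN^2$ with index $j<0$ is at most
$C\abs j^{-3/2}(1+\abs j/n)\abs{a_j}^2$. Let $J$ be a positive integer. We use (ii)
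for $j\ge0$, \eqref{pointwise} for $-\sqrt n\le j<-J$, and (iv) for $j<-\sqrt n$. As
$\mu^{-1}\sum_{\abs j\le\sqrt n}\abs j=O(1)$, this gives
$$
\cN^2\le C+C\sum_{-J\le j<0}\abs{a_j}^2+CJ^{-2}\cN^2,
$$
with $C$ independent of $J$. Fix $J$ so large that the last term can be absorbed.
Since $\abs{a_0}\ge c$, we conclude that
\begin{equation}\label{compact}
c^2\le\cN^2\le C\sum_{-J\le j\le0}\abs{a_j}^2 .
\end{equation}

A subsequence of $(A,B)/\cN$ converges weakly in $H^{-3/4}\times H^{-5/4}$, say to
$(A^\infty,B^\infty)$. By \eqref{compact}, $A^\infty\ne0$. By (ii), the coefficients
of $A^\infty$ vanish for $j\ge1$. By \eqref{pointwise}, they are $O(\abs j^{-3/4})$
for $j<0$. Hence $A^\infty\in L^2$, and then (ii) and (iii) give
$B^\infty\in H^{-1/2}$. By \eqref{almostorth}, the limit satisfies \eqref{orth} for
every model solution. This contradicts Lemma \ref{rigid}.
\end{proof}

\section{Proof of \eqref{sharp}}

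Let $\lambda^2=\mu^2+\pi^2/\alpha^2$, and let $\mathcal D_n$ be the space of
$u\in H^2(S)\cap H^1_0(S)$ which vanish where $w\ge\lambda^{-1/4}$. We claim that for
every $\ep>0$ there is an $M$ such that, for infinitely many $n$, some
$u\in\mathcal D_n$ satisfies
$$
\norm u=1,\qquad\norm{Pu}\le\ep,\qquad\norm u_{L^2(W)}\le M\lambda^{-3/4}.
$$
This implies \eqref{sharp}: we let $\ep$ tend to zero, each time choosing $n$ so large
that $\omega(\lambda)\ge M$.

Suppose that the claim fails for some $\ep$. Then there are numbers $\ep_n\to0$ such
that, for all large $n$,
\begin{equation}\label{contra}
\norm u\le\ep^{-1}\norm{Pu}+\ep_n\lambda^{3/4}\norm u_{L^2(W)},\qquad u\in\mathcal D_n .
\end{equation}

We first select the values of $n$. For fixed $j\ge1$ and $n=\nu^2$,
$$
\alpha z_j^{1/2}/\pi=\nu\,\alpha\sqrt{2j}+O_j(\nu^{-1}).
$$
By Dirichlet's theorem on simultaneous approximation, there is a sequence of integers
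$\nu\to\infty$ along which
\begin{equation}\label{tuning}
\sin(\alpha z_j^{1/2})\to0\qquad\text{for each fixed }j\ge1 .
\end{equation}
We restrict $n$ to this sequence.

Next we dualize \eqref{contra}. Let $\phi=\sin(\pi x/\alpha)\sin(\mu y)$ in $R$, and
$\phi=0$ in $W$. By \eqref{contra} and the Hahn--Banach theorem, there are
$v,g\in L^2(S)$, with $g$ supported in $W$, such that
\begin{equation}\label{dual}
\ang{u,\phi}=\ang{Pu,v}+\ang{u,g}\quad(u\in\mathcal D_n),\qquad
\norm v\le C,\qquad\norm g=o(\lambda^{3/4}).
\end{equation}
By symmetry we may take $v$ and $g$ odd in both $x$ and $y$. Thus $Pv=\phi-g$ in the
region $w<\lambda^{-1/4}$.

Let $\zeta(x)$ be a smooth cutoff supported in that region. For $u\in H^2\cap H_0^1$,
applying \eqref{dual} to $\zeta u$ shows that $\ang{Pu,\zeta v}$ is continuous in the
$H^1$ norm of $u$. Hence $\zeta v\in H^1_0(S)$. Since $S$ is convex, elliptic
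regularity \cite[Theorem 3.2.1.2]{Gr} then gives $\zeta v\in H^2(S)$ for all such
$\zeta$. Choosing $\zeta=1$ on $R$ with $\zeta'=O(\lambda^{1/4})$, we also get
$$
\norm{\nabla v}_{L^2(R)}^2\le\Re\ang{\Lap v,\zeta^2v}+\norm{\zeta'v}^2\le C\lambda^2 .
$$

We now check the hypotheses of Proposition \ref{key}. Hypothesis (i) follows from
\eqref{dual}. In $R$ the modes of $v$ are odd in $x$, so
\begin{align*}
v_0&=\frac{\alpha x}{2\pi}\cos\frac{\pi x}\alpha+c_0\sin\frac{\pi x}\alpha,\\
v_j&=c_j\sin(z_j^{1/2}x)\qquad(1\le j<n),\\
v_j&=a_j\,\frac{\sinh(\abs{z_j}^{1/2}x)}{\sinh(\abs{z_j}^{1/2}\alpha)}\qquad(j<0).
\end{align*}
The last line gives (iii). Since $\norm v\le C$, we have $\sum\abs{c_j}^2\le C$, and
together with \eqref{tuning} this gives (ii). The bounds on $v$ and $\nabla v$ in
$L^2(R)$ give
$$
\sum_{j<0}\abs{z_j}^{-1/2}\abs{a_j}^2\le C,\qquad
\sum_{j<0}\abs{z_j}^{1/2}\abs{a_j}^2\le Cn^2 .
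$$
The weight in (iv) is at most $C\abs{z_j}^{-1/2}$ for $\sqrt n<\abs j\le n$, and at
most $Cn^{-5/2}\abs{z_j}^{1/2}$ for $\abs j>n$. So (iv) holds too.

Proposition \ref{key} now gives $a_0\to0$. But $a_0=v_0(\alpha)=-\alpha^2/2\pi$. This
contradiction proves the claim, and completes the proof of Theorem \ref{main}.

\section{Proof of \eqref{bb}}\label{sec:bb}

Fix a compact interval $I\subset(0,\infty)$, on which constants may depend, and put
$\Lambda(\alpha)=\mu^2+\pi^2/\alpha^2$. We shall show that for most $\alpha\in I$ there
is an eigenvalue within $O(\mu^{-1/2})$ of $\Lambda(\alpha)$, and then that it
usually moves slowly with $\alpha$. The averaging over a complexified parameter is
taken from Li and Zworski \cite{LZ}. The final counting argument is that of Hassell
\cite{Ha}, in the form given to it in \cite{LZ}. The new ingredient is the lower
bound in Lemma \ref{scatter}, which allows us to vary the rectangle alone and yields
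the rate.

Let $\lambda^2\in\Lambda(I)$, and attach to $W_+$ the half-strip $w<0$, $\abs y<1$. In
this domain we consider the solutions of $Pv=0$ which are odd in $y$, vanish on the
boundary, and satisfy $b_j=\abs{z_j}^{1/2}a_j$ for $j<0$. The last condition says that
these modes decay in the strip. Put $k_j=z_j^{1/2}$ for $1\le j<n$, put
$k_0=\mu^{1/2}$, and define
$$
p_j^\pm=k_j^{-1/2}(b_j\pm ik_ja_j),\qquad0\le j<n .
$$
If $p_0^+=2i\mu^{1/4}$ and $p_0^-=\theta p_0^+$, then
\begin{equation}\label{theta}
a_0=1-\theta,\qquad b_0=i\mu^{1/2}(1+\theta).
\end{equation}

\begin{lemma}\label{scatter}
For large $n$, each $p^+\in\mathbb C^n$ comes from exactly one such solution, and
$p^-=\cS p^+$ for a unitary matrix $\cS$. Moreover $\abs{1+\cS_{00}}\ge c_0$, where
$c_0>0$ is independent of $n$ and of $\lambda^2\in\Lambda(I)$.
\end{lemma}

\begin{proof}
Green's formula gives $\Im\sum b_j\bar a_j=0$, that is, $\abs{p^+}=\abs{p^-}$. If
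$p^+=0$, then $a_j=b_j=0$ for $j\ge0$. By \eqref{R1},
$\cE=\sum(\abs{b_j}^2+z_j\abs{a_j}^2)=0$, and then \eqref{R2} and \eqref{R3} give $v=0$.

For existence, we look among the odd functions in $H^1(W_+)$ vanishing on the arc for
a $v$ such that, for all $\varphi$ in this space,
$$
\int_{W_+}\big(\nabla v\cdot\nabla\bar\varphi-\lambda^2v\bar\varphi\big)
+\sum_{j<n}b_j\,\overline{a_j(\varphi)}=0 .
$$
Here $b_j$ stands for $\abs{z_j}^{1/2}a_j$ if $j<0$, and for $k_j^{1/2}p_j^+-ik_ja_j$ if
$j\ge0$. The form is bounded, by the trace theorem applied to the even extension of $v$
in $w$, continued by zero to the whole strip. It is a compact perturbation of a
coercive form. Any solution extends mode by mode to the half-strip, and is locally
$H^2$ up to the boundary. So existence follows from uniqueness, by the Fredholm
alternative.

Suppose now that $\cS_{00}\to-1$ along some sequence with $n\to\infty$. Take
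$p_0^+=2i\mu^{1/4}$ and $p_j^+=0$ for $j\ge1$. By \eqref{theta}, $a_0\to2$ and
$b_0=o(\mu^{1/2})$. For $j\ge1$ we have $b_j=-ik_ja_j$, and by unitarity
$$
\sum_{j\ge1}k_j\abs{a_j}^2=\mu^{1/2}(1-\abs{\cS_{00}}^2)=o(\mu^{1/2}).
$$
As $k_j\ge c\mu^{1/2}$, hypothesis (ii) of Proposition \ref{key} holds, and (iii) holds
by definition. As $k_j\le\lambda$, \eqref{R1} gives $\cE\le C\mu^{3/2}$. Then \eqref{R2}
gives
$$
2\norm{v_w}_{L^2(W_+)}^2+\sum_{j<0}\abs{z_j}^{1/2}\abs{a_j}^2
\le\cE+\abs{a_0b_0}\le C\mu^{3/2}.
$$
This implies (iv), since the weight there is at most $Cn^{-3/2}\abs{z_j}^{1/2}$. By
\eqref{R3} it also implies $\norm v_{L^2(W_+)}^2\le C\mu^{1/2}$, which is (i). Hence
$a_0\to0$, a contradiction.
\end{proof}

\begin{lemma}\label{near}
Let $0<\ep<1$. For all large $n$, and all $\alpha\in I$ outside a set of measure at
most $C\ep$, the stadium has an eigenvalue at distance less than
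$\eta=C\ep^{-1}\mu^{-1/2}$ from $\Lambda(\alpha)$. Here $C$ does not depend on $\ep$.
\end{lemma}

\begin{proof}
Divide $I$ into intervals of equal length $\delta\in[K\mu^{-1/2},2K\mu^{-1/2}]$, where
$K$ is a large constant. Let $I'$ be one of them, with centre $\alpha'$, and fix
$\lambda^2=\Lambda(\alpha')$. Then $\cS$ and the $k_j$ do not depend on $\alpha$. For
$\Im\alpha\ge0$ we impose
\begin{equation}\label{closing}
p_0^+=2i\mu^{1/4},\qquad p_j^+=e^{2ik_j\alpha}p_j^-\quad(1\le j<n).
\end{equation}
Let $*$ denote the indices $1\le j<n$, and let
$D=\operatorname{diag}(e^{2ik_j\alpha})_{1\le j<n}$. The determinant of $1-D\cS_{**}$ is
entire in $\alpha$ and has no zeros in $\Im\alpha>0$. Away from its isolated real zeros,
\eqref{closing} has a unique solution, and $p_0^-=\theta(\alpha)p_0^+$ with
$$
\theta(\alpha)=\cS_{00}+\cS_{0*}(1-D\cS_{**})^{-1}D\cS_{*0}.
$$
This function is holomorphic in $\Im\alpha>0$. It satisfies $\abs\theta\le1$ there,
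because $\abs{p^+}=\abs{p^-}$ and $\abs{p_j^+}\le\abs{p_j^-}$ for $j\ge1$. At
$\alpha'+i\delta$ we have $\norm D\le e^{-cK}$. So we may fix $K$, depending only on
$I$, such that $\abs{1+\theta(\alpha'+i\delta)}\ge c_0/2$.

The function $\Re(1+\ep+\theta)^{-1}$ is positive, bounded and harmonic. It is at most
$2/c_0$ at $\alpha'+i\delta$, and at least $1/(4\ep)$ wherever $\abs{1+\theta}\le\ep$.
By Poisson's formula, the set of $\alpha\in I'$ with $\abs{1+\theta(\alpha)}\le\ep$ has
measure at most $C\ep\delta$.

For almost every other $\alpha\in I'$, \eqref{theta} provides a solution $v$ with
$b_0\ne0$ and $\abs{a_0}\le2\ep^{-1}\mu^{-1/2}\abs{b_0}$. In the coordinate
$x=w+\alpha$, condition \eqref{closing} says that $v_j$ is a multiple of $\sin(k_jx)$
for $j\ge1$. Let $\zeta(x)$ be smooth, equal to $0$ near $x=0$ and to $1$ for
$x\ge\alpha/2$. Define $u=v$ in $W_+$, and for $0\le x\le\alpha$ put
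$$
u_j=v_j\quad(j\ge1),\qquad u_j=\zeta v_j\quad(j<0),\qquad
u_0=-\frac\alpha\pi\,b_0\sin\frac{\pi x}\alpha+a_0\zeta .
$$
The Cauchy data match at $x=\alpha$, so the odd extension of $u$ in $x$ lies in
$H^2(S)\cap H_0^1(S)$. For large $n$ we have $\norm u\ge c\abs{b_0}$. The modes $j<0$
decay at a rate at least $c\mu^{1/2}$, so they contribute $O(\mu^{-\infty})\norm u$ to
$Pu$. The mode $j=0$ contributes
$O(\abs{\lambda^2-\Lambda(\alpha)}\abs{b_0}+\abs{a_0})$. Since
$\abs{\lambda^2-\Lambda(\alpha)}\le C\mu^{-1/2}$, we obtain
$\norm{(\Lap-\Lambda(\alpha))u}\le C\ep^{-1}\mu^{-1/2}\norm u$. The spectral theorem
completes the proof.
\end{proof}

Let $E_1(\alpha)\le E_2(\alpha)\le\dots$ be the Dirichlet eigenvalues of $S$. Rescaling
$x$ by $\alpha$ in the rectangle turns the eigenvalue problem into an analytic family of
forms on a fixed domain. By analytic perturbation theory \cite[Chapter VII]{Ka}, each
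$E_i$ is locally Lipschitz, and for almost every $\alpha$ there is a normalized
eigenfunction $u$ with eigenvalue $E_i$ such that
\begin{equation}\label{hadamard}
E_i'(\alpha)=-\frac1\alpha\int_R\big(\abs{u_x}^2-\abs{u_y}^2+E_i\abs u^2\big)\,dx\,dy
=-2\cE .
\end{equation}
The last equality holds because the integral in $y$ is independent of $x$ in $R$. By
\eqref{R1} it equals $\cE$, which is thus the same for both wings.

Put $h_i=E_i-\Lambda$. By \eqref{hadamard}, $h_i'\le C$ on $I$. The integral of $h_i'$
over $\{\abs{h_i}<\eta\}$ is the increment of $h_i$ truncated at $\pm\eta$, so it is at
least $-2\eta$. Hence
$$
\int_{\{\abs{h_i}<\eta\}}\max(-h_i',0)\,d\alpha
\le2\eta+C\abs{\{\alpha\in I:\abs{h_i}<\eta\}} .
$$
Dirichlet--Neumann bracketing with squares of side $E^{-1/4}$ gives Weyl's law with
remainder $O(E^{3/4})$, uniformly for $\alpha\in I$. So the set $\{\abs{h_i}<\eta\}$ is
nonempty for only $O(\mu^2)$ indices $i$, and each $\alpha$ lies in at most
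$C\mu^{3/2}$ of these sets. Summing over $i$,
$$
\sum_i\int_{\{\abs{h_i}<\eta\}}\max(-h_i',0)\,d\alpha\le C\ep^{-1}\mu^{3/2}.
$$
We combine this with Chebyshev's inequality and Lemma \ref{near}. For large $n$, all
$\alpha\in I$ outside a set of measure $C\ep$ admit an index $i$ with
$\abs{h_i}<\eta$ and $-h_i'\le\ep^{-2}\mu^{3/2}$. The set of $\alpha\in I$ for which this
happens for infinitely many $n$ therefore has measure at least $\abs I-C\ep$. Since $\ep$
and $I$ are arbitrary, \eqref{hadamard} shows that almost every stadium has a sequence of
normalized eigenfunctions with $\cE=O(\lambda^{3/2})$.

For these eigenfunctions, integrating \eqref{divid} over $S$ with $A=x\pa_x$, as in
\cite{BHW}, gives
$$
2\norm{u_x}^2=\int_{\pa S\cap W}(\alpha+w)\,w\abs{\nd u}^2\,dl\le C\cE\le C\lambda^{3/2}.
$$
Then \eqref{R3}, applied in each wing, gives
$\lambda^2\norm{wu}_{L^2(W)}^2\le C\lambda^{3/2}$. This proves \eqref{bb}.

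\section{Concluding remarks}

Theorem \ref{main} settles the power of $\lambda$ for $o(1)$ quasimodes, although we do
not know whether $\omega$ in \eqref{sharp} can be taken bounded. We have not determined
the best power for exact eigenfunctions. By \eqref{sharp}, any improvement of
\eqref{threequarters} for them must use more than the smallness of $f_\lambda$, and by
\eqref{lower} only the frequencies just above $\frac\pi2\mathbb Z$ can fall far below
$\lambda^{-1/4}$. Theorem \ref{eigen} suggests that the true exponent is $1/4$. However,
\eqref{bb} carries the weight $w$, and so does not by itself bound the mass in a thin
layer next to $R$.

At a positive distance from $R$, a polynomial lower bound for eigenfunctions remains
open. Theorem \ref{eigen} shows that in almost every stadium such a bound could be no
better than $c\lambda^{-1/4}$. We also do not know whether Theorem \ref{eigen} holds for
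every $\alpha$, as \eqref{sharp} does.

\begin{thebibliography}{99}

\bibitem{BB} V. M. Babich and V. S. Buldyrev, \emph{Short-wavelength diffraction theory:
asymptotic methods}, Springer, 1991.

\bibitem{BSS} A. B\"acker, R. Schubert and P. Stifter, \emph{On the number of bouncing
ball modes in billiards}, J. Phys. A \textbf{30} (1997), 6783--6795.

\bibitem{Bun} L. A. Bunimovich, \emph{On the ergodic properties of nowhere dispersing
billiards}, Comm. Math. Phys. \textbf{65} (1979), 295--312.

\bibitem{BHW} N. Burq, A. Hassell and J. Wunsch, \emph{Spreading of quasimodes in the
Bunimovich stadium}, Proc. Amer. Math. Soc. \textbf{135} (2007), 1029--1037.

\bibitem{BZ} N. Burq and M. Zworski, \emph{Bouncing ball modes and quantum chaos}, SIAM
Rev. \textbf{47} (2005), 43--49.

\bibitem{Ch} H. Christianson, \emph{A non-concentration estimate for partially
rectangular billiards}, arXiv:1305.4653.

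\bibitem{GL} P. G\'erard and E. Leichtnam, \emph{Ergodic properties of eigenfunctions for
the Dirichlet problem}, Duke Math. J. \textbf{71} (1993), 559--607.

\bibitem{Gr} P. Grisvard, \emph{Elliptic problems in nonsmooth domains}, Pitman, 1985.

\bibitem{Ha} A. Hassell, \emph{Ergodic billiards that are not quantum unique ergodic},
with an appendix by A. Hassell and L. Hillairet, Ann. of Math. \textbf{171} (2010),
605--618.

\bibitem{HMR} H. Hedenmalm and A. Montes-Rodr\'\i guez, \emph{Heisenberg uniqueness pairs
and the Klein--Gordon equation}, Ann. of Math. \textbf{173} (2011), 1507--1527.

\bibitem{HM} L. Hillairet and J. L. Marzuola, \emph{Nonconcentration in partially
rectangular billiards}, Anal. PDE \textbf{5} (2012), 831--854.

\bibitem{Ka} T. Kato, \emph{Perturbation theory for linear operators}, 2nd ed., Springer,
1976.

\bibitem{KPV} C. E. Kenig, G. Ponce and L. Vega, \emph{Oscillatory integrals and
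regularity of dispersive equations}, Indiana Univ. Math. J. \textbf{40} (1991), 33--69.

\bibitem{LZ} Z. Li and M. Zworski, \emph{Bouncing-ball modes in ergodic billiards},
arXiv:2609.36501.

\bibitem{OH} P. W. O'Connor and E. J. Heller, \emph{Quantum localization for a strongly
classically chaotic system}, Phys. Rev. Lett. \textbf{61} (1988), 2288--2291.

\bibitem{RV} D. Radchenko and M. Viazovska, \emph{Fourier interpolation on the real
line}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{129} (2019), 51--81.

\end{thebibliography}

\end{document}
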